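\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\D}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\Rec}{\operatorname{Rec}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title[Singular diffusion limit of the BTW sandpile]{Singular diffusion limit of the Bak--Tang--Wiesenfeld sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}
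\keywords{self-organized criticality, abelian sandpile, hydrodynamic limit, singular diffusion, stochastic fast diffusion, multivalued SPDE}
\subjclass[2020]{Primary: 60K35; Secondary: 60H15, 35K67, 82C27}

\begin{abstract}
We consider the Bak--Tang--Wiesenfeld sandpile in dimension $d\ge2$, with integer heights and instantaneous avalanches, driven by random exchanges of grains between neighboring sites and by a slow input. We prove that under diffusive scaling the density converges to the solution of a singular fast diffusion equation, which is an SPDE if the input approximates a Wiener process. The singularity lies exactly at the stationary density of the classical sandpile: the nonlinearity is finite below this density and infinite above it. In the plane it diverges at $17/8$ at least like a simple pole, up to a logarithm. This establishes, for the Bak--Tang--Wiesenfeld toppling rule, the singular diffusion mechanism of self-organized criticality proposed by Carlson, Chayes, Grannan and Swindle in 1990.
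\end{abstract}
\maketitle

\section{Introduction}

We derive singular, possibly multivalued diffusion equations of the type
\begin{align}
dX_t&\in\D\Phi(X_t)\,dt+dg_t,\label{eq:spde}\\
X_0&=g_0\nonumber
\end{align}
from the Bak--Tang--Wiesenfeld (BTW) sandpile \cite{BTW,Dhar}. The equation is posed on $\cO=(0,1)^d$, $d\ge2$, with zero Dirichlet boundary conditions for $\Phi(X)$. The forcing $g$ is continuous in time and space, for example a $C(\bar\cO)$-valued Wiener process.

The sandpile consists of integer heights on $\cO_N=\{1,\dots,N-1\}^d$. A site of height at least $2d$ topples by sending one grain to each neighbor, and grains leaving $\cO_N$ are lost. The system is driven in two ways. At rate one, a grain is moved along each directed edge, regardless of the current heights, which may therefore become negative. In addition, grains are slowly added or removed, with cumulative density $g_t$ at time $N^2t$. After every such event all topplings are carried out instantaneously. Thus we keep the original toppling rule and the complete separation of driving and relaxation.

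We prove two theorems. The first (Section \ref{sec:hydro}) is the hydrodynamic limit: there is a nondecreasing function $\Phi:\R\to[0,\infty]$, depending on $d$ only, such that the density at time $N^2t$ converges to the solution of \eqref{eq:spde}. The second (Section \ref{sec:sing}) locates the singularity of $\Phi$. Let $\zeta$ be the stationary density of the classical sandpile, that is, the limiting mean height of a uniform recurrent configuration on a large cube. For $d=2$ one has $\zeta=17/8$ \cite{PPR,KW}. We show that
\[
0<\Phi(r)<\infty\quad\text{for }r<\zeta,\qquad\Phi(r)=\infty\quad\text{for }r>\zeta,
\]
and that in the plane
\[
\Phi\big(\tfrac{17}8-\ve\big)\ge\frac{c}{\ve\log(1/\ve)}\quad\text{for small }\ve>0.
\]
As $r\to-\infty$, $\Phi(r)$ is of order $1/|r|$, as for fast diffusion with exponent $m=-1$.

Carlson, Chayes, Grannan and Swindle \cite{CCGS} proposed that a driven sandpile organizes itself to a critical state because its conservative dynamics has a diffusion limit which is singular at the critical density; see \cite{CS} for a survey. Such limits were proved in \cite{CCGS,CGST} for simpler particle systems which are attractive and reversible. The BTW dynamics is not attractive, and its invariant measures below the critical density are not known. To our knowledge, no hydrodynamic limit with instantaneous avalanches has been proved for it in dimension $d\ge2$.

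A second line of work starts from a continuum model in which the toppling rule is represented by the sign function \cite{BJ,BDPR}. For the resulting stochastic sign fast diffusion equation, Gess and R\"ockner \cite{GR} proved well-posedness by means of stochastic variational inequalities. The derivation of such equations from lattice models was taken up by Ba\v nas, Gess and Neu\ss\ \cite{BGN}. They treat the weakly driven Zhang model and the undriven BTW model for $d=1$, with real heights, without separation of time scales, and with the amount moved in one toppling tending to zero. In the regime considered here the sign function does not survive. It is replaced by the mean toppling rate $\Phi$.

The main obstacle is arithmetic: topplings preserve the class of a configuration in the sandpile group. Accordingly, the scaling limits of static sandpiles, obtained by Pegden and Smart \cite{PS} and Bou-Rabee \cite{BR}, are governed by fully nonlinear operators. Moreover, the threshold density of the fixed-energy sandpile differs from the stationary density, provably on several graphs and numerically on $\Z^2$ \cite{FLW}. Levine \cite{Lev} showed on a fixed finite graph that mixing in the group removes this discrepancy. Our starting point is that random exchanges make the class on a cube of side $n$ uniform in time $O(\log n)$, which is negligible on the diffusive scale. Hence a stationary evolution can be coupled to the sandpile after adding an arbitrary harmonic function to its odometer. This is the reason why only the Laplacian appears in \eqref{eq:spde}, and why the singularity sits at $\zeta$. The proof of convergence also uses the idea from \cite{PS} of defining the limit operator through supersolutions and an Alexandroff type estimate, perturbed test functions \cite{Ev}, and a one-block estimate in the spirit of \cite{GPV}.

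Some questions remain open. We do not prove that $\Phi$ is continuous or strictly increasing. For $d\ge3$ we do not decide whether the graph of $\Phi$ has a vertical asymptote at $\zeta$ or ends there in a vertical half-line. Finally, the proofs use that the exchanges do not depend on the state.

\subsection{Notation}
On $\Z^d$ we set $\D f(x)=\sum_{y\sim x}(f(y)-f(x))$, $\ip fh=\sum_xf(x)h(x)$ and $|\nabla f|^2=\sum_e(\nabla_ef)^2$, the last sum running over undirected edges. Functions on a finite set $\La$ are extended by zero, $\partial\La$ is the outer boundary, and $G_\La$ is the inverse of $-\D$ on $\La$. We write $G=G_{\cO_N}$ and $\|f\|_{-1}^2=\ip f{Gf}$. Further, $P_s=e^{s\D}$ is the Dirichlet heat semigroup on $\cO_N$ and $\cG$ is the Green operator of $\cO$. We write $f^N\rightharpoonup f$ if $f^N(\fl{N\cdot})\to f$ weakly in $L^d(\cO)$.

We use the following standard consequences of random walk estimates (cf.\ \cite{LL}). First,
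\begin{equation}\label{eq:green}
f^N\rightharpoonup f\quad\text{implies}\quad N^{-2}(Gf^N)(\fl{N\cdot})\to\cG f\text{ uniformly.}
\end{equation}
Second, $G(x,x)\le N$, $\|P_sf\|_\infty\le Cs^{-1/2}\|f\|_{\ell^d}$ and $\|\nabla P_sf\|_\infty\le Cs^{-1/2}\|f\|_\infty$. Third, if $f$ is harmonic on a cube of side $R$, its third differences on the inner half are at most $CR^{-3}\|f\|_\infty$. If $f$ is superharmonic there, its value at the center dominates a weighted average of its values with weights at most $CR^{-d}$.

The abbreviation whp means with probability tending to one as $N\to\infty$. For random fields, $o(N^2)$ is meant in probability, uniformly in space and for times of order $N^2$. The values of constants $c,C>0$ may vary.

\section{The hydrodynamic limit}\label{sec:hydro}

Attach independent Poisson clocks of rate one to the directed edges of $\Z^d$. Let $M_t(x)$ be the number of rings in $(0,t]$ on edges into $x$, minus the number on edges out of $x$. The cumulative input is a right-continuous path $\xi=\xi^N:[0,\infty)\to\Z^{\cO_N}$ with locally finitely many jumps. The odometer $u_t(x)$ is the number of topplings of $x$ during $[0,t]$, so that the sandpile is
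\[
\eta_t=\xi_t+M_t+\D u_t\le2d-1\quad\text{on }\cO_N.
\]
We set $U^N(t,x)=N^{-2}u_{N^2t}(Nx)$, interpolated multilinearly in $x$. For a compact interval $I$, let $\xi_I^+,\xi_I^-$ be the pointwise maximum and minimum of $\xi_t$ over $t\in N^2I$, and let $g_I^\pm$ be those of $g_t$ over $t\in I$. We assume:
\begin{enumerate}
\item[(I)] $g\in C([0,\infty)\times\bar\cO)$, $g_0\le0$, and $\xi^\pm_I\rightharpoonup g_I^\pm$ for every compact interval $I$.
\end{enumerate}
The condition $g_0\le0$ includes the empty initial state and excludes a macroscopic avalanche at time zero. We take $\xi$ deterministic, since inputs independent of the clocks are covered by conditioning. For example, (I) holds almost surely with $g_t=ft$ if grains are dropped on each site at Poisson rate $f/N^2$. For any $g$ as in (I), such as a Wiener path, it holds almost surely for
\begin{equation}\label{eq:round}
\xi_t(x)=\big\lfloor g(\fl t/N^2,x/N)+\vartheta_x\big\rfloor,\qquad\vartheta_x\text{ i.i.d.\ uniform on }[0,1].
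\end{equation}

We identify $\Phi$ with the graph $r\mapsto[\Phi(r-),\Phi(r+)]\cap\R$. Substituting $X=g+\D U$ turns \eqref{eq:spde} into
\begin{equation}\label{eq:pde}
\partial_tU\in\Phi(g+\D U),
\end{equation}
which makes sense for each continuous path $g$.

\begin{defn}\label{def:sol}
An upper semicontinuous function $U$ is a subsolution of \eqref{eq:pde} if, for smooth $\psi$,
\[
\partial_t\psi\le\Phi((g+\D\psi)+)
\]
at each local maximum of $U-\psi$ in $(0,\infty)\times\cO$. A lower semicontinuous function $U$ is a supersolution if $\partial_t\psi\ge\Phi((g+\D\psi)-)$ at each local minimum. The distribution-valued path $X=g+\D U$ is a solution of \eqref{eq:spde} if $U\in C([0,\infty)\times\bar\cO)$ is a sub- and supersolution which vanishes for $t=0$ and on $\partial\cO$.
\end{defn}

Solutions are unique by Lemma \ref{lem:visc} in Appendix \ref{app:comp}. The nonlinearity is defined as the least toppling rate needed to keep a given density stable.

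\begin{defn}\label{def:flow}
A \emph{stationary flow} consists of Poisson clocks as above, on the time axis $\R$, and of integer-valued right-continuous processes $\eta_t(x),u_t(x)$, $(t,x)\in\R\times\Z^d$, such that:
\begin{enumerate}[(i)]
\item $u$ is nondecreasing in $t$, $u_0=0$, and $\eta_t=\eta_0+M_t+\D u_t\le2d-1$.
\item The joint law of $\eta$, $du$ and the clocks is invariant under space-time shifts, and $\eta_0(0)$, $u_1(0)$ are integrable.
\item The clocks after time $0$ are independent of the history of $\eta$, $du$ and the clocks up to time $0$.
\end{enumerate}
We call $\E\eta_0(0)$ its density and $\E u_1(0)$ its rate. With $\inf\emptyset=\infty$ we set
\[
\Phi(r):=\inf\{\text{rate of an ergodic stationary flow of density at least }r\}.
\]
\end{defn}

Topplings of stable sites are allowed in a stationary flow. Clearly $\Phi$ is nondecreasing.

\begin{rem}\label{rem:erg}
Almost all ergodic components of a stationary flow are stationary flows. For an ergodic flow, the spatial averages of $\eta_0$ converge in $L^1$ to the density, and $u_t(0)/t$ converges in $L^1$ to the rate.
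\end{rem}
\begin{proof}
Up to null sets, shift-invariant events are measurable with respect to the history up to time $0$. Hence (iii) survives conditioning on them. The two limits exist by the ergodic theorem, and it suffices to see that they are invariant under all shifts. By (i), the spatial average of $\eta_t$ does not depend on $t$. Also by (i), $x\mapsto\lim_tu_t(x)/t$ is harmonic on $\Z^d$. Being nonnegative, it is constant.
\end{proof}

\begin{thm}\label{thm:hydro}
Let $d\ge2$ and assume {\rm(I)}. Then \eqref{eq:spde} has a unique solution $X=g+\D U$. For every $T>0$ we have $U^N\to U$ uniformly on $[0,T]\times\bar\cO$ in probability, and for every $\theta\in C_c^\infty(\cO)$
\[
\sup_{t\le T}\Big|N^{-d}\sum_x\theta(x/N)\,\eta_{N^2t}(x)-\ip{X_t}\theta\Big|\to0\quad\text{in probability.}
\]
\end{thm}

We first prove equicontinuity of $U^N$ in space (Section \ref{sec:apriori}), then compare $U^N$ with polynomials (Section \ref{sec:poly}), and finally pass to the limit (Section \ref{sec:proof}).

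\subsection{A priori estimates}\label{sec:apriori}
For deterministic $f_s$, the integral $J=\int_0^t\ip{f_s}{dM_s}$ satisfies
\begin{equation}\label{eq:mgf}
\E J^2=2\int_0^t|\nabla f_s|^2ds,\qquad\log\E e^{\alpha J}=2\int_0^t\sum_e\big(\cosh(\alpha\nabla_ef_s)-1\big)ds.
\end{equation}
Let $y_t=\int_0^tP_{t-s}\,dM_s$ and $Y_t=\int_0^ty_s\,ds$, so that $y=M+\D Y$ on $\cO_N$.

\begin{lem}\label{lem:noise}
We have $GM=o(N^2)$, $Y=o(N^2)$ and $\E\ip{y_t}f^2\le\ip ff$ for all $f$.
\end{lem}
\begin{proof}
The last bound follows from \eqref{eq:mgf} and $2\int_0^\infty|\nabla P_sf|^2ds=\ip ff$. The variables $GM_t(x)$ and $Y_t(x)$ correspond to $f_s=G\delta_x$ and $f_s=(1-P_{t-s})G\delta_x$. In both cases $|\nabla f_s|^2\le G(x,x)\le N$. By \eqref{eq:mgf} with $\alpha=\pm N^{-3/2}$, for $t\le N^2T$ each exceeds $N^{7/4}$ in modulus with probability at most $Ce^{-N^{1/4}}$. Take a union bound over $x$ and over a time grid of mesh $N^{-2d-3}$. Whp each grid interval contains at most one relevant ring, which changes $GM$ by at most $\sqrt N$, and $|y|\le N^{d+3}$. This covers the remaining times.
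\end{proof}

For $\lambda>0$ we define a real-valued barrier $b=b^\lambda$ on $\cO_N$. Let $b_0=0$, and at each ring let $b_t$ be the least function with $b_t\ge b_{t-}$ and
\begin{equation}\label{eq:barrier}
M_t+\D b_t\le\lambda\quad\text{on }\cO_N.
\end{equation}
It is the increasing limit obtained by visiting the sites cyclically and raising $b(x)$ as long as \eqref{eq:barrier} fails at $x$.

\begin{lem}\label{lem:barrier}
There is $C=C(d)$ such that for all $\lambda,T>0$, whp $b^\lambda_{N^2T}\le CTN^2/\lambda$.
\end{lem}
\begin{proof}
Let $w=b-GM$, $\alpha=N^{-3/2}$ and $f=e^{\alpha w}$, so that $f=1$ outside $\cO_N$. Set
\[
F(w)=|\nabla f|^2+\alpha\lambda\sum_{x\in\cO_N}f(x)^2.
\]
While $b(x)$ is being raised we have $\D w(x)\ge\lambda$, and thus $\D f(x)\ge\alpha\lambda f(x)$ by convexity. Hence
\[
\partial F/\partial w(x)=2\alpha f(x)\big(\alpha\lambda f(x)-\D f(x)\big)\le0,
\]
so the relaxation does not increase $F$.

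The two clocks of an edge $e=\{x,x'\}$ change $w$ by $\pm\gamma_e$, where $\gamma_e=G(\delta_x-\delta_{x'})$. Fix an edge $e'=\{z,z'\}$ with $z'\in\cO_N$, and put $p_e=\alpha\gamma_e(z)$ and $q_e=\alpha(\gamma_e(z')-\gamma_e(z))$. By symmetry of $G$,
\[
\sum_ep_e^2=\alpha^2G(z,z)\le\alpha^2N,\qquad\sum_eq_e^2=\alpha^2|\nabla\gamma_{e'}|^2\le\alpha^2,
\]
since $|\nabla\gamma_{e'}|^2$ is the effective resistance across $e'$. If $w$ is replaced by $w+s\gamma_e$, the difference $f(z)-f(z')$ becomes $e^{sp_e}\big(f(z)-f(z')+f(z')(1-e^{sq_e})\big)$. For $|s|\le1$ the second derivative of its square is at most
\[
C(p_e^2+q_e^2)(\nabla_{e'}f)^2+Cq_e^2f(z')^2.
\]
Likewise, the second derivative of $f(z)^2$ is at most $Cp_e^2f(z)^2$. Summing, we get for $N\ge\lambda^2$
\[
\sum_e\big(F(w+\gamma_e)+F(w-\gamma_e)-2F(w)\big)\le C\Big(\alpha^2N+\frac\alpha\lambda\Big)F\le\frac{C_0\alpha}\lambda F.
\]
By Gronwall's inequality $\E e^{2\alpha\max w_t}\le N^de^{C_0\alpha t/\lambda}$. Hence $\max w_{N^2T}>C_0TN^2/\lambda$ has probability at most $N^de^{-C_0T\sqrt N/\lambda}$, and Lemma \ref{lem:noise} gives the claim.
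\end{proof}

\begin{lem}\label{lem:equi}
For all $T,\ve>0$ there is $\kappa>0$ such that whp $U^N(\kappa,\cdot)\le\ve$ and
\[
|U^N(t,x)-U^N(t,x')|\le\ve\quad\text{for }t\le T,\ |x-x'|\le\kappa.
\]
\end{lem}
\begin{proof}
Let $W_t=\max_{s\le t}(u_s-b^\lambda_s)_+$, so that $u_t-b_t^\lambda\le W_t\le u_t$. If $W_t(x)>0$, the maximum is attained at a time $s$ at which $x$ topples. Then $\eta_s(x)\ge0$, and therefore
\begin{equation}\label{eq:W}
\D W_t(x)\ge\D(u_s-b^\lambda_s)(x)\ge-\xi_s(x)-\lambda.
\end{equation}
Let $A=2d+\max_{s\le N^2T}|\xi_s|$. By (I), $\|A\|_{\ell^d}\le CN$. On all of $\cO_N$ we have
\[
\D W_t\ge-A-\lambda,\qquad\D v_t\le A,\quad\text{where }v_t=u_t-GM_t.
\]
Taking $\lambda=1$ gives $u_t\le G(A+1)+b^1_t\le CN^2$ whp. Next,
\[
P_sv_t-v_t\le\int_0^sP_rA\,dr\le CN\sqrt s,\qquad W_t-P_sW_t\le CN\sqrt s+\lambda s.
\]
Choose $s=\ve^2N^2$ and $\lambda=1/\ve$. By Lemmas \ref{lem:noise} and \ref{lem:barrier}, whp $|u_t-P_su_t|\le C\ve N^2$ for all $t\le N^2T$. Since $\|\nabla P_su_t\|_\infty\le CN/\ve$, the equicontinuity follows.

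For the initial layer let $I=[0,\kappa]$, $\omega=\max(g_I^+)_+$ and $f=\xi_I^+-g_I^+(\cdot/N)$. Then $Gf=o(N^2)$ by \eqref{eq:green}. By \eqref{eq:W}, the function $W_{N^2\kappa}-G(f+\lambda+\omega)$ is subharmonic where $W_{N^2\kappa}>0$, and elsewhere it is at most $o(N^2)$. The maximum principle gives
\[
U^N(\kappa,\cdot)\le C(\lambda+\omega+\kappa/\lambda)+o(1).
\]
Take $\lambda=\sqrt\kappa$, and note that $\omega\to0$ as $\kappa\to0$ because $g_0\le0$.
\end{proof}

\subsection{Comparison with polynomials}\label{sec:poly}
Fix $I=[t_1,t_2]\subset(0,\infty)$ and a closed cube $D\subset\cO$. Let $Q=I\times D$, $\partial_pQ=(\{t_1\}\times D)\cup(I\times\partial D)$ and $D_N=ND\cap\Z^d$. Let
\[
\vp(t,x)=at+p(x),
\]
where $a\in\R$ and $p$ is a polynomial of degree at most two.

\begin{lem}\label{lem:lower}
Suppose that for some $r$ we have $a<\Phi(r)$ and $g+\D p>r$ on $Q$. Then for each $\ve>0$, whp
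\[
\sup_Q(\vp-U^N)\le\sup_{\partial_pQ}(\vp-U^N)+\ve.
\]
\end{lem}
\begin{proof}
Choose $\gamma>0$ such that $a+2\gamma<\Phi(r)$ and $g+\D p\ge r+2\gamma$ near $Q$. For $t\in N^2I$ the configuration $\eta^-_t=\xi_I^-+M_t+\D u_t\le\eta_t$ is stable. Write $f^\ell(t,x)$ for the average of $f$ over $[t,t+\ell]\times(x+\{0,\dots,\ell-1\}^d)$, and set $\rho^\ell=(\eta^-)^\ell$ and $a^\ell=\partial_tu^\ell$.

\textbf{Step 1:} One-block estimate. Let $(\tau,Z)$ be an independent uniform point of $Q_N=[N^2t_1,N^2t_2-\ell]\times D_N$. We claim that
\begin{equation}\label{eq:block}
\lim_{\ell\to\infty}\limsup_{N\to\infty}\P\big(\rho^\ell(\tau,Z)\ge r+\gamma,\ a^\ell(\tau,Z)\le a+\gamma\big)=0
\end{equation}
along a suitable subsequence of any given sequence of $N$. This suffices for the lemma.

Let $\theta\in C_c^\infty(\cO)$ with $\theta\ge1_D$, and $\theta_N=\theta(\cdot/N)$. By Lemmas \ref{lem:noise} and \ref{lem:equi}, whp
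\[
\ip{\theta_N}{M_t+\D u_t}=\ip{\D\theta_N}{u_t-GM_t}=O(N^d).
\]
Hence whp the average of $2d-1-\eta^-\ge0$ over $Q_N$ is at most $C$. Since $u\le CN^2$, the average of $u_{t+s}-u_{t+s'}$ is at most $C(s-s')$ for fixed $s>s'$.

Now view $\eta^-$, $du$ and the clocks from $(\tau,Z)$, using the product topology for $\eta^-_\tau$ and the vague topology for the counting measures. By the above bounds the laws are tight, and any limit is shift invariant and has finite means. In particular it has no fixed jump times. Thus Definition \ref{def:flow}(i) passes to the limit at each fixed time, and then holds at all times by right-continuity. Property (iii) passes to the limit as well. So the limit is a stationary flow.

By the ergodic theorem, its block averages $(\rho^\ell,a^\ell)$ converge to the density and the rate of the ergodic component. By Remark \ref{rem:erg} and the definition of $\Phi$, almost surely the density is less than $r$ or the rate is at least $\Phi(r)$. This proves \eqref{eq:block}.

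\textbf{Step 2:} An Alexandroff type inequality. Let $w$ be a function on $Q_N$ which is Lipschitz in $t$, and nonpositive at the initial time and at the boundary sites of $D_N$. We claim that
\begin{equation}\label{eq:abp}
\sum_x\big(\max_tw_+(t,x)\big)^2\le CN^2\int\sum_x(\partial_tw)_+(-\D w)_+\,dt,
\end{equation}
with sums over the interior sites. Let $\Gamma_t$ be the least function which is superharmonic in the interior, vanishes at the boundary sites and dominates $\max_{s\le t}w_+(s,\cdot)$. It is Lipschitz and nondecreasing in $t$, it vanishes initially, and
\[
\tfrac12\tfrac d{dt}|\nabla\Gamma_t|^2=\sum_x\partial_t\Gamma_t(x)\,(-\D\Gamma_t(x))\quad\text{for a.e.\ }t.
\]
If $-\D\Gamma_t(x)>0$, then $\Gamma(x)$ equals the running maximum at all times near $t$. If also $\partial_t\Gamma_t(x)>0$, it follows that $\Gamma_t(x)=w(t,x)$. As $\Gamma\ge w$, we then have $\partial_t\Gamma=\partial_tw$ and $-\D\Gamma\le-\D w$ at $(t,x)$. Integration and Poincar\'e's inequality give \eqref{eq:abp}.

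\textbf{Step 3:} Conclusion. Set $V=u-Y-G(\xi_I^--g_I^-(\cdot/N))$. Then $V=u+o(N^2)$ and $\D V=\eta^--y-g_I^-(\cdot/N)$. With $m=\sup_{\partial_pQ}(\vp-U^N)$ define
\[
w(t,x)=N^2\big(\vp(t/N^2,x/N)-m-\ve/4\big)-V^\ell(t,x).
\]
By Lemma \ref{lem:equi} and the monotonicity of $u$ in time, Step 2 applies to $w$ whp. Moreover,
\[
\partial_tw=a-a^\ell+y^\ell,\qquad-\D w\le\rho^\ell-y^\ell-r-2\gamma.
\]
Since $a^\ell\ge0$ and $\rho^\ell\le2d-1$, we obtain
\[
(\partial_tw)_+(-\D w)_+\le C\,1_{\{\rho^\ell\ge r+\gamma,\ a^\ell\le a+\gamma\}}+C(y^\ell)^2,
\]
with $C$ independent of $\ell$ and $N$. By Lemma \ref{lem:noise}, $\E(y^\ell)^2\le\ell^{-d}$. In view of \eqref{eq:block}, the right-hand side of \eqref{eq:abp}, divided by $N^{d+4}$, tends to zero in mean as $N\to\infty$ and then $\ell\to\infty$.

On the other hand, suppose that $\sup_Q(\vp-U^N)>m+\ve$. By Lemma \ref{lem:equi} and monotonicity, outside an event of vanishing probability we then have $\max_tw\ge\ve N^2/4$ on at least $cN^d$ sites, with $c$ independent of $\ell$. The lemma follows from \eqref{eq:abp} and Markov's inequality.
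\end{proof}

\begin{lem}\label{lem:upper}
Suppose that for some $r$ we have $a>\Phi(r)$ and $g+\D p<r$ on $Q$. Then for each $\ve>0$, whp
\[
\sup_Q(U^N-\vp)\le\sup_{\partial_pQ}(U^N-\vp)+\ve.
\]
\end{lem}
\begin{proof}
Choose an ergodic stationary flow $(\eta^*,u^*,M^*)$ of density $\rho^*\ge r$ and rate $a^*<a$. Let $\tilde p\in C_c^\infty(\cO)$ agree with $\vp(t_1,\cdot)$ near $D$. The continuous function $\chi=\rho^*-g_I^+-\D\tilde p$ is positive on $D$. As in \eqref{eq:round}, choose integer-valued $\chi^N\rightharpoonup\chi$ with $\chi^N\ge0$ on $D_N$. Let $s=N^2t_1$.

\textbf{Step 1:} Coupling. By Lemma \ref{lem:mix}, the classes of
\[
\omega=\xi_I^++\chi^N+M_s\qquad\text{and}\qquad\omega^*=\eta_0^*+M^*_N
\]
in the sandpile group $\cK(\cO_N)$ are both within $o(1)$ of uniform in total variation. First sample the stationary flow. Using only the class of $\omega^*$ and independent randomness, sample the clocks of the sandpile on $[0,s]$ so that the two classes agree whp. For the clocks of the sandpile after time $s$, use those of the flow after time $N$. The latter are independent of $\omega^*$ by Definition \ref{def:flow}(iii). Hence the sandpile has the correct law.

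\textbf{Step 2:} A supersolution. If the classes agree, then for $t\in N^2I$
\[
k_t:=G(\omega-\omega^*)+u^*_{N+t-s}+\fl{(a-a^*)(t-s)}
\]
is integer-valued and nondecreasing in $t$, and
\begin{equation}\label{eq:super}
\xi_I^++\chi^N+M_t+\D k_t=\eta^*_{N+t-s}\le2d-1\quad\text{on }\cO_N.
\end{equation}
In particular $\xi_t+M_t+\D k_t\le2d-1$ on $D_N$.

By Remark \ref{rem:erg}, $N^{-2}G\eta_0^*(\fl{N\cdot})\to\cG\rho^*$ in $L^1(\cO)$ in probability. Indeed, we may truncate $\eta_0^*$ from below, apply \eqref{eq:green}, and bound the remainder by $\|G\|_{\ell^1\to\ell^1}\le N^2$. Since $\cG(g_I^++\chi-\rho^*)=\tilde p$, for each $t\in I$ we get
\begin{equation}\label{eq:L1}
N^{-2}k_{N^2t}(\fl{N\cdot})\to\tilde p+a(t-t_1)\quad\text{in }L^1(\cO),\text{ in probability.}
\end{equation}
By \eqref{eq:super}, the Laplacian of $k_t-G(\xi_I^++\chi^N+M_t)$ is at most $2d-1$, and the subtracted term converges uniformly after rescaling. The mean value inequality on cubes of side $\kappa N$, with $\kappa$ small, thus turns \eqref{eq:L1} into a lower bound which is uniform on $D$. By monotonicity it is also uniform in time:
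\[
k_t(x)\ge N^2\vp(t/N^2,x/N)-o(N^2)\quad\text{on }N^2I\times D_N.
\]

\textbf{Step 3:} Conclusion. Let $m=\sup_{\partial_pQ}(U^N-\vp)$. By Step 2 and Lemma \ref{lem:equi}, whp $u\le k+\lceil N^2(m+\ve/2)\rceil$ at time $s$ and at the boundary sites of $D_N$. By Lemma \ref{lem:least} this holds on all of $N^2I\times D_N$. By \eqref{eq:L1}, $(U^N-\vp-m-\ve/2)_+\to0$ in $L^1(D)$ in probability for each $t\in I$. Lemma \ref{lem:equi} and monotonicity make the convergence uniform on $Q$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hydro}}\label{sec:proof}
Every subsequence has a further subsequence along which, almost surely, the conclusions of Lemmas \ref{lem:equi}, \ref{lem:lower} and \ref{lem:upper} hold eventually for each choice of rational data. Along it let
\[
\overline U(z)=\limsup_{N\to\infty,\,z'\to z}U^N(z'),\qquad\underline U(z)=\liminf_{N\to\infty,\,z'\to z}U^N(z').
\]
By Lemma \ref{lem:equi}, both functions are locally bounded and vanish for $t=0$ and on $\partial\cO$.

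Suppose that $\underline U-\psi$ has a local minimum at $z_0=(t_0,x_0)$ and that $\partial_t\psi<\Phi((g+\D\psi)-)$ there. Then there is $r$ with $g+\D\psi>r$ and $\partial_t\psi<\Phi(r)$ at $z_0$. Let $p_0$ be the second order Taylor polynomial of $\psi(t_0,\cdot)$ at $x_0$, and set
\begin{gather*}
\vp(t,x)=p_0(x)-\ve|x-x_0|^2+(\partial_t\psi(z_0)+\ve)(t-t_0),\\
Q=[t_0-s^2,t_0+s^3]\times(x_0+[-s,s]^d).
\end{gather*}
On $\partial_pQ$ we have $\vp-\psi\le-\ve s^2+O(s^3)$. For small $\ve$ and then small $s$, the hypotheses of Lemma \ref{lem:lower} hold, while
\[
(\vp-\underline U)(z_0)>\max_{\partial_pQ}(\vp-\underline U).
\]
Both facts persist when $\vp$ and $Q$ are replaced by nearby rational data. This contradicts the conclusion of Lemma \ref{lem:lower}, so $\underline U$ is a supersolution. In the same way Lemma \ref{lem:upper} shows that $\overline U$ is a subsolution.

By Lemma \ref{lem:visc}, $\overline U\le\underline U$. Thus $U^N$ converges locally uniformly along the subsequence, and its limit $U$ defines a solution. By uniqueness, $U$ is deterministic and does not depend on the subsequence. Finally,
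\[
\ip{\theta_N}{\eta_t}=\ip{\theta_N}{\xi_t}+\ip{\D\theta_N}{u_t-GM_t}.
\]
The convergence of the density follows from this, Lemma \ref{lem:noise}, and (I) applied to a fine partition of $[0,T]$.\qed

\section{The singularity and the stationary density}\label{sec:sing}

Let $\Rec(\La)$ be the set of recurrent configurations on $\La$ (cf.\ Appendix \ref{app:rec}). The uniform law on $\Rec(\La)$ is the stationary law of the classical sandpile, which is driven by additions only \cite{Dhar}. The stationary density $\zeta$ is the limit of its mean height over large cubes (cf.\ Lemma \ref{lem:mean}).

\begin{thm}\label{thm:sing}
Let $d\ge2$.
\begin{enumerate}[(i)]
\item $\Phi(r)<\infty$ for $r<\zeta$, and $\Phi(r)=\infty$ for $r>\zeta$.
\item $\Phi(r)\ge c/(2d-r)$ for $r\le\zeta$, and $\Phi(r)\le C/|r|$ for $r\le-2$.
\item If $d=2$, then $\Phi(\frac{17}8-\ve)\ge c/(\ve\log\frac1\ve)$ for all small $\ve>0$.
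\end{enumerate}
\end{thm}

In particular, a system which is filled quickly on the diffusive time scale retains the input up to density $\zeta$ and expels the rest.

\begin{cor}
Let $X^f$ be the solution of \eqref{eq:spde} with $g_t=ft$. For every $m>0$ we have $X^f_{m/f}\to\min(m,\zeta)$ in distributions as $f\to\infty$.
\end{cor}
\begin{proof}
Let $h=\cG1$ and $0<r<\zeta<r'$. By Theorem \ref{thm:sing}(i), $0$ and $(ft-r')h$ are subsolutions of \eqref{eq:pde}, and $\Phi(r)t+(ft-r)_+h$ is a supersolution. Hence $U(m/f,\cdot)\to(m-\zeta)_+h$ uniformly, by Lemma \ref{lem:visc}.
\end{proof}

The longest part of the proof of Theorem \ref{thm:sing} is the finiteness of $\Phi$, which we treat first.

\subsection{Finiteness below the stationary density}
We build a barrier for the odometer from recurrent configurations on small blocks. The rare blocks on which these have too low a density are compensated by a real-valued corrector.

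\begin{lem}\label{lem:finite}
Let $\delta\in(0,1)$ and $\rho=\zeta-3\delta>0$. For $\ve>0$ let $U$ be the limit in Theorem \ref{thm:hydro} for $g_t=\rho\min(1,(t/\ve-1)_+)$. Then
\[
\int_\cO U(3\ve,x)\,dx\le C\ve,
\]
with $C$ independent of $\ve$.
\end{lem}
\begin{proof}
We use the input \eqref{eq:round} for a fixed typical $\vartheta$, and let $N-1$ run through the powers of two. The final value $\bar\xi$ of the input satisfies $\xi_t\le\bar\xi$ and $\bar\xi\rightharpoonup\rho$. Let $\omega=\bar\xi+M_N$, and let $\sigma_N\in\Rec(\cO_N)$ be equivalent to $\omega$. Then $\sigma_N$ is independent of the clocks after time $N$. By Lemma \ref{lem:mix}, its law is at most twice the uniform law.

\textbf{Step 1:} A corrector for the exchanges. Let $\tau=\delta/8d$, $s_n=N+n\tau$ and $\tilde M_n=M_{s_n}-M_N$. Let $a_n(x)$ be the number of rings on edges out of $x$ during $(s_{n-1},s_n]$. These are independent Poisson variables of mean $\delta/4$, and
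\begin{equation}\label{eq:mn}
\xi_t+M_t\le m_n:=\omega+\tilde M_n+a_n\quad\text{for }t\in(s_{n-1},s_n].
\end{equation}
With $k(\cdot,\cdot)$ from Lemma \ref{lem:energy}, set $b_0=0$ and $b_n=b_{n-1}+k(\tilde M_n+\D b_{n-1},a_n)$. Then
\[
z_n:=\delta-\tilde M_n-a_n-\D b_n\ge0.
\]
The increment $\tilde M_n-\tilde M_{n-1}$ is centered and independent of the past. By \eqref{eq:mgf}, its expected squared $\|\cdot\|_{-1}$ norm is $2\tau|\cO_N|$. Summing the estimate of Lemma \ref{lem:energy} over the steps therefore gives $\E\sum_xb_n(x)\le CnN^d$.

\textbf{Step 2:} A corrector for the bad sites. Let $\ell$ be large and as in Lemma \ref{lem:ld}, and let $B_x$ be the cube of side $\ell$ with central site $x$. Let $C_1$ be the constant from Lemma \ref{lem:tame}. Call $x$ \emph{good at step $n$} if $B_x\subset\cO_N$ and the following holds. For every $j:\partial B_x\to\Z$ with $|j|\le C_1\ell^2+1$, the configuration $\sigma\in\Rec(B_x)$ equivalent to
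\begin{equation}\label{eq:class}
\sigma_N+\tilde M_n+a_n+\fl{z_n}+\D(\fl{b_n}+j)\quad\text{on }B_x
\end{equation}
satisfies
\begin{equation}\label{eq:dense}
G_{B_x}(\sigma-\zeta+\delta)(x)\ge0.
\end{equation}
All other sites are called bad.

Condition on the clocks after time $N$. For each $j$, the map $\sigma_N|_{B_x}\mapsto\sigma$ is then a fixed bijection of $\Rec(B_x)$. There are at most $e^{C\ell^{d-1}\log\ell}$ choices of $j$. By Lemmas \ref{lem:shell} and \ref{lem:ld}, if $B_{x_1},\dots,B_{x_i}\subset\cO_N$ are disjoint and $\ell$ is large, then
\[
\P(x_1,\dots,x_i\text{ are bad at step }n)\le2e^{-ci\ell^d}.
\]

Let $a_n'$ be $2d$ times the indicator of the bad sites. Consider a subcube of $\cO_N$ of large side $s$. The sites with $B_x\not\subset\cO_N$ form a fraction $O(\ell/s)$ of it. Split the other sites into their residue classes modulo $\ell$. If the average of $a_n'$ over the subcube exceeds $\delta/2$, then at least a fraction $\delta/8d$ of some class is bad. For a class of $i$ sites, this has probability at most $2^{i+1}e^{-ci\ell^d\delta/8d}$. Fix $\ell$ so large that this decays exponentially in $i$. Then $a_n'$ satisfies the hypothesis of Lemma \ref{lem:energy}.

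Set $\beta_0=0$ and $\beta_n=\beta_{n-1}+k(\D\beta_{n-1},a_n')$. Then
\begin{equation}\label{eq:beta}
\E\sum_x\beta_n(x)\le CnN^d,\qquad-2d\le\D\beta_n\le\delta-a_n'.
\end{equation}
The lower bound follows by induction, since $\D\beta_n=\delta-a_n'$ where $\beta_n>\beta_{n-1}$, and $\D\beta_n\ge\D\beta_{n-1}$ elsewhere.

\textbf{Step 3:} The barrier. Let $L=4d\ell^2+1$ and
\[
S_n=G(\omega-\rho)+b_n+\beta_n+nL+A_0,
\]
where $A_0$ is the least nonnegative integer for which $u_N\le S_0$. By Lemmas \ref{lem:noise} and \ref{lem:equi}, $S_0=o(N^2)$. On $\cO_N$ we have
\begin{equation}\label{eq:S}
m_n+\D S_n=\rho+\delta-z_n+\D\beta_n.
\end{equation}
We claim that $u_{s_n}\le S_n$ for all $n$. Assume this for $n-1$, and perform the topplings in $(s_{n-1},s_n]$ one at a time. Suppose that a toppling at $x$ is the first to violate $u\le S_n$.

Let $x$ be bad. Just before this toppling we have $u\le S_n$ and $u(x)>S_n(x)-1$. By \eqref{eq:mn}, \eqref{eq:beta} and \eqref{eq:S}, the height at $x$ is at most
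\[
m_n(x)+\D S_n(x)+2d\le\rho+2\delta<2d.
\]
So $x$ cannot topple.

Let $x$ be good. Take the integer function $k$ on $B_x\cup\partial B_x$ with $k=\fl{S_n}$ on $\partial B_x$ for which
\[
\sigma:=m_n+\fl{z_n}+\D k\in\Rec(B_x).
\]
We show that $\sigma$ satisfies \eqref{eq:dense}. The function $j_0=G(\omega-\sigma_N)$ is integer-valued. By odd reflection, $G(\sigma_N-\rho)+\beta_n$ extends to a bounded function on $\Z^d$ whose Laplacian is at most $4d$ in modulus. Lemma \ref{lem:tame} thus gives
\[
\fl{S_n}=j_0+H+\fl{b_n}+j\quad\text{on }B_x\cup\partial B_x,
\]
where $H$ and $j$ are integer-valued, $H$ is harmonic and $|j|\le C_1\ell^2+1$. Now $\omega+\D j_0=\sigma_N$, and the values of $k$ and $j$ inside $B_x$ do not affect the class. Hence $\sigma$ is equivalent to a configuration of the form \eqref{eq:class}, and \eqref{eq:dense} holds.

By \eqref{eq:beta} and \eqref{eq:S},
\[
\sigma-\zeta+\delta\le\D(k-S_n)\le4d\ \text{ on }B_x,\qquad-1\le k-S_n\le0\ \text{ on }\partial B_x.
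\]
The maximum principle gives $k\ge S_n-L\ge S_{n-1}\ge u_{s_{n-1}}$ on $B_x$. Together with \eqref{eq:dense} it also gives $k(x)\le S_n(x)$. Moreover $m_n+\D k\le\sigma\le2d-1$ on $B_x$, and $u\le k$ on $\partial B_x$ up to and including the toppling in question. By Lemma \ref{lem:least}, after this toppling we still have $u(x)\le k(x)\le S_n(x)$. This contradiction proves the claim.

Finally take $n=\lceil3\ve N^2/\tau\rceil$. Then $\E\sum_x(S_n-S_0)(x)\le C\ve N^{d+2}$, and the lemma follows from Theorem \ref{thm:hydro} and Fatou's lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sing}}
\textbf{Step 1:} $\Phi<\infty$ below $\zeta$. In the setting of Lemma \ref{lem:finite}, suppose that $\Phi(\rho-\delta)=\infty$. Fix a nonzero $\psi\in C_c^\infty(\cO)$ with $\psi\ge0$ and $|\D\psi|<\delta$. Since $U$ is a supersolution, the function $U-\psi+K(t-5\ve/2)^2$ has no local minimum in $(2\ve,3\ve)\times\cO$. For large $K$ it is nonnegative on the boundary of this set. Hence $U(3\ve,\cdot)\ge U(5\ve/2,\cdot)\ge\psi$, which contradicts Lemma \ref{lem:finite} for small $\ve$. Thus $\Phi(\zeta-4\delta)<\infty$ for all small $\delta$.

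\textbf{Step 2:} $\Phi=\infty$ above $\zeta$. Consider a stationary flow of density $\rho$ and rate $a$. Let $\La=\{1,\dots,n-1\}^d$ and $t=K\log n$, with $K$ from Lemma \ref{lem:mix}. Let $\sigma\in\Rec(\La)$ be equivalent to $\eta_0+M_t$, and let $k=G_\La(\eta_0+M_t-\sigma)$. Then $\sigma+\D(u_t-k)=\eta_t$ is stable on $\La$, and $u_t-k\ge0$ on $\partial\La$. Lemma \ref{lem:least}(ii) gives $u_t\ge k$. As also $u_t\ge0$, every $w:\La\to\R$ with $-\D w\ge0$ on $\La$ satisfies
\begin{equation}\label{eq:key}
at\sum_{x\in\La}(-\D w)(x)\ge\E\big(\ip w{\eta_0+M_t-\sigma}\big)_+.
\end{equation}
Given $\eta_0$, the law of $\sigma$ has density $1+O(1/n)$ with respect to the uniform law. For $w=1_\La$ we obtain
\[
Can^{d-1}\log n\ge(\rho-\zeta-o(1))|\La|.
\]
Hence $\rho\le\zeta$, which completes the proof of (i).

\textbf{Step 3:} Proof of (iii). Let $d=2$ and $r=\zeta-1/n$, and consider a flow of density $\rho\ge r$ and rate $a$. We apply \eqref{eq:key} to $w(x)=\sin(\pi x_1/n)\sin(\pi x_2/n)$. Here $\sum_\La(-\D w)\le C$, and $\E\ip w{M_t}^2\le Ct$ by \eqref{eq:mgf}. Replace $\sigma$ by an independent uniform $\sigma'\in\Rec(\La)$, at the cost of a factor two, and use Jensen's inequality in $\eta_0$. This yields
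\begin{equation}\label{eq:pole}
Ca\log n+C\sqrt{\log n}\ge\E\big(\ip w{r-\sigma'}\big)_+.
\end{equation}
By Lemma \ref{lem:mean}, $\E\ip w{r-\sigma'}\ge-Cn$. We show that the fluctuations are at least of the same order.

Choose $cn^2$ disjoint $3\times3$ squares on which $w\ge1/2$. Call a square full if its eight outer sites have height $3$. By Lemma \ref{lem:shell}, each square is full with probability at least $4^{-9}$, given the heights outside it. So at least $c'n^2$ squares are full, except with probability $e^{-c'n^2}$. Condition on the set of full squares and on all heights other than those at their centers. Again by Lemma \ref{lem:shell}, the heights at these centers are independent and uniform on $\{0,1,2,3\}$.

Hence $\ip w{r-\sigma'}=Z+R$, where $Z$ is the conditional mean and $R$ is conditionally a sum of independent, bounded, centered variables. Off the exceptional event, the conditional variance of $R$ is at least $c_0^2n^2$. Let $\Psi(z)=\E(z+c_0n\mathcal N)_+$, with $\mathcal N$ standard normal. This function is convex and increasing. The Berry--Esseen bound in Wasserstein distance and Jensen's inequality give, for large $n$,
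\[
\E(Z+R)_+\ge\E\Psi(Z)-C\ge\Psi(-Cn)-C\ge cn.
\]
By \eqref{eq:pole}, $\Phi(\zeta-1/n)\ge cn/\log n$. Since $\Phi$ is monotone and $\zeta=17/8$, this proves (iii).

\textbf{Step 4:} Proof of (ii). In a stationary flow, stability at the origin implies
\[
M_t(0)_+\le2d-1-\eta_0(0)+2d\,u_t(0).
\]
We have $\E M_t(0)_+\ge c_1\sqrt t$ for $t\ge1$, with $c_1\in(0,1)$. If the density is at least $r$ and the rate is $a$, it follows that $c_1\sqrt t\le2d-r+2dat$. The choice $c_1\sqrt t=2(2d-r)$ gives $a\ge c/(2d-r)$.

For the upper bound let $\xi\equiv g\equiv-\lambda$, with $\lambda$ a positive integer. By \eqref{eq:barrier}, $\xi+M_t+\D\fl{b_t^\lambda}$ is stable. Lemmas \ref{lem:least} and \ref{lem:barrier} give $U(t,\cdot)\le Ct/\lambda$. Let $0<a<\Phi(-\lambda-1)$ and let $x_0$ be the center of $\cO$. Then $at-|x-x_0|^2/4d$ is a subsolution, and for short times it is nonpositive on the parabolic boundary. By Lemma \ref{lem:visc}, $a\le C/\lambda$. Thus $\Phi(-\lambda-1)\le C/\lambda$.\qed

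\appendix

\section{Comparison of sub- and supersolutions}\label{app:comp}

\begin{lem}\label{lem:visc}
Let $\Phi:\R\to[0,\infty]$ be nondecreasing and $g$ continuous. Let $V$ be a bounded subsolution and $V'$ a bounded supersolution of \eqref{eq:pde} on $[0,T)\times\bar\cO$. If $V\le V'$ for $t=0$ and on $\partial\cO$, then $V\le V'$.
\end{lem}
\begin{proof}
Let $\tilde V=V'+\ve/(T-t)+\ve(d-|x|^2)$, and suppose that $\sup(V-\tilde V)>0$. For small $\kappa$, the function $V(z)-\tilde V(z')-|z-z'|^2/\kappa$ attains its maximum at interior space-time points $z,z'$, and $|z-z'|\to0$ as $\kappa\to0$. Apply the Crandall--Ishii lemma \cite[Theorem 3.2]{CIL} in all $d+1$ variables. It gives a limiting superjet of $V$ at $z$ and a limiting subjet of $\tilde V$ at $z'$, with the same time derivative $a\in\R$ and with spatial Hessians $A\le A'$.

The functions $\Phi(\cdot+)$ and $\Phi(\cdot-)$ are upper and lower semicontinuous, respectively. Hence the inequalities of Definition \ref{def:sol} extend to limiting jets, and
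\[
\ve T^{-2}+\Phi\big((g(z')+\operatorname{tr}A'+2d\ve)-\big)\le a\le\Phi\big((g(z)+\operatorname{tr}A)+\big).
\]
This contradicts the monotonicity of $\Phi$ once $g(z)-g(z')<2d\ve$. Now let $\ve\to0$.
\end{proof}

\section{Recurrent configurations and the sandpile group}\label{app:rec}

Let $\La\subset\Z^d$ be finite. A configuration $\sigma\in\Z^\La$ is stable if $\sigma\le2d-1$. A nonempty set $F\subset\La$ is forbidden for $\sigma$ if, for each $x\in F$, $\sigma(x)$ is less than the number of neighbors of $x$ in $F$. A stable configuration without forbidden sets is recurrent. Restrictions of recurrent configurations are recurrent. Two configurations are equivalent if they have the same class in the sandpile group $\cK(\La)=\Z^\La/\D\Z^\La$. Each class contains exactly one recurrent configuration \cite{Dhar,Jar}. Part (i) of the next lemma is the least action principle of \cite{FLP}.

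\begin{lem}\label{lem:least}
{\rm(i)} Let $\La\subset\cO_N$. Let $k_t:\La\cup\partial\La\to\Z$ be nondecreasing in $t\in[s,s']$, with $\xi_t+M_t+\D k_t\le2d-1$ on $\La$ for $t\in(s,s']$. If $u_s\le k_s$ on $\La$, then $u\le k$ persists on $\La$ as long as it holds on $\partial\La$.

{\rm(ii)} Let $\sigma\in\Rec(\La)$ and $j:\La\cup\partial\La\to\Z$. If $j\ge0$ on $\partial\La$ and $\sigma+\D j$ is stable on $\La$, then $j\ge0$.
\end{lem}
\begin{proof}
(i) If $u\le k_t$ with equality at $x\in\La$, then the height at $x$ is at most $(\xi_t+M_t+\D k_t)(x)\le2d-1$. So $x$ does not topple. (ii) If $\min j<0$, then the set where the minimum is attained is forbidden for $\sigma$.
\end{proof}

The next proof uses the characters of the sandpile group, as in the study of the classical sandpile chain in \cite{HJL}.

\begin{lem}\label{lem:mix}
There is $K=K(d)$ with the following property. For every cube $\La$ of side at most $n$, $n\ge2$, and every $t\ge K\log n$, the density of the class of $M_t$ with respect to the uniform law on $\cK(\La)$ lies in $[1-\frac1n,1+\frac1n]$.
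\end{lem}
\begin{proof}
The characters of $\cK(\La)$ are given by the functions $\theta:\Z^d\to\R/\Z$ which vanish off $\La$ and satisfy $\D\theta=0$ on $\La$. Lift $\nabla\theta$ to an antisymmetric function $\omega$ on the edges, with values in $[-\frac12,\frac12]$. Then
\[
\E e^{2\pi i\ip\theta{M_t}}=\exp\Big(-2t\sum_e(1-\cos2\pi\omega_e)\Big)\le\exp\Big(-ct\sum_e\omega_e^2\Big).
\]
The divergences of $\omega$ at the sites of $\La$ and its circulations around the plaquettes touching $\La$ are integers. There are at most $Cn^d$ of them, and the sum of their squares is at most $C\sum_e\omega_e^2$.

These integers determine $\theta$. Indeed, the difference of two lifts with the same data is a gradient $\nabla f$. The function $f$ is harmonic on $\La$ and constant on the connected set $\Z^d\setminus\La$, so it is constant. By Fourier inversion, the density differs from one by at most $(\sum_{j\in\Z}e^{-ctj^2})^{Cn^d}-1$.
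\end{proof}

For a cube $B$ of side $n\ge3$, let $B^\circ$ be the concentric cube of side $n-2$. The shell $B\setminus B^\circ$ is connected, since $d\ge2$.

\begin{lem}\label{lem:shell}
Let $B\subset\La$ and $\sigma\in\Rec(\La)$. Replace $\sigma$ by $2d-1$ on the shell and by any element of $\Rec(B^\circ)$ on $B^\circ$. Then the result is recurrent. Consequently, for uniform $\sigma$ and $E\subset\Rec(B)$,
\[
\P\big(\sigma|_B\in E\ \big|\ \sigma|_{\La\setminus B}\big)\le e^{Cn^{d-1}}|E|/|\Rec(B)|.
\]
\end{lem}
\begin{proof}
Let $F$ be forbidden for the new configuration. If $F$ misses the shell, then $F\cap B^\circ$ or $F\setminus B$ is forbidden, which is impossible. A site of height $2d-1$ in $F$ has all its neighbors in $F$. So if $F$ meets the shell, it contains the shell and $\partial B$. Then $F\cup B$ is forbidden for $\sigma$, which is again impossible. Thus, given $\sigma|_{\La\setminus B}$, the number of equally likely values of $\sigma|_B$ is at least $|\Rec(B^\circ)|\ge(2d)^{-|B\setminus B^\circ|}|\Rec(B)|$.
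\end{proof}

In the next two proofs, $\mathcal T$ is the uniform spanning tree of the graph obtained from $\Z^d$ by contracting $\Z^d\setminus\La$ to one vertex, the sink, and deleting the resulting self-loops. The first proof builds on the relation between heights and loops in \cite{LP}.

\begin{lem}\label{lem:mean}
Let $\La$ be a cube and $\sigma$ uniform on $\Rec(\La)$. As the side tends to infinity, $|\La|^{-1}\E\sum_x\sigma(x)$ has a limit $\zeta$. If $w:\La\to[0,\infty)$ changes by at most $L$ between neighbors in $\La$, then
\[
\E\ip w\sigma\le\zeta\sum_xw(x)+dL|\La|.
\]
\end{lem}
\begin{proof}
Let $J(x)$ be the number of neighbors of $x$ in $\La$ whose path in $\mathcal T$ to the sink passes through $x$. It is known that $\P(\sigma(x)=i)=\sum_{j\le i}\P(J(x)=j)/(2d-j)$, see \cite{JW,Jar}. Thus
\[
\E\sigma(x)=\tfrac12\big(2d-1+\E J(x)\big).
\]
By a loop we mean an oriented, unrooted simple cycle, including an edge traversed back and forth. For a loop $\gamma\subset\La$, let $q_\La(\gamma)$ be the probability that $\mathcal T$ contains the path obtained by deleting one step of $\gamma$. Let $q_\La(\gamma,x)$ be the probability that, in addition, $x$ is the vertex of this path closest to the sink in $\mathcal T$. Contracting the vertices of $\gamma$ shows that neither number depends on the deleted step.

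Loops through $x$ correspond bijectively to simple paths from a neighbor of $x$ to $x$. Hence
\[
\E J(x)=\sum_{\gamma\ni x}q_\La(\gamma,x),\qquad\sum_{x\in\gamma}q_\La(\gamma,x)=q_\La(\gamma),\qquad\sum_{\gamma\ni x}q_\La(\gamma)\le2d.
\]
The probability that $\mathcal T$ contains a given set of edges increases with $\La$ \cite{BLPS}. So $q_\La(\gamma)$ increases to a translation invariant limit $q(\gamma)$. Let $\kappa=\sum_{\gamma\ni0}q(\gamma)/|\gamma|$. By dominated convergence, $|\La|^{-1}\sum_x\E J(x)\to\kappa$, and so $\zeta=(2d-1+\kappa)/2$. Finally,
\[
\sum_xw(x)\E J(x)\le\sum_{\gamma\subset\La}q(\gamma)\Big(\frac1{|\gamma|}\sum_{x\in\gamma}w(x)+L|\gamma|\Big)\le\kappa\sum_xw(x)+2dL|\La|.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:ld}
For $\delta>0$ there are $c>0$ and arbitrarily large $\ell$ such that the following holds. If $B$ is a cube of side $\ell$ with central site $x$, and $\sigma$ is uniform on $\Rec(B)$, then
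\[
\P\big(G_B(\sigma-\zeta+\delta)(x)<0\big)\le e^{-c\ell^d}.
\]
\end{lem}
\begin{proof}
We first show that on a cube $\La$ of large side $n$, a uniform $\sigma\in\Rec(\La)$ satisfies
\begin{equation}\label{eq:ld}
\P\Big(\sum_y\sigma(y)\le(\zeta-\delta/2)n^d\Big)\le e^{-cn^d}.
\end{equation}
Order the edges by i.i.d.\ uniform labels. An edge $e\notin\mathcal T$ is called active if it is the smallest edge of the cycle in $\mathcal T\cup\{e\}$. By Merino's theorem \cite{Mer}, for any fixed order, $\sum_y\sigma(y)$ has the law of the number of edges inside $\La$ plus the number $A$ of active edges.

Let $A_L\le A$ count the active edges whose cycle has length at most $L$. Then $\E(A-A_L)\le Cn^d/L$. We extend $A_L$ to arbitrary edge sets $T$ as the number of $e\notin T$ which are smallest in some cycle of length at most $L$ in $T\cup\{e\}$. Changing the state or the label of one edge changes $A_L$ by at most $CL^d$. Given $\mathcal T$, we apply McDiarmid's inequality to the labels. To $\E[A_L|\mathcal T]$ we apply \cite[Theorem 1.1]{PP}, which states that a $1$-Lipschitz function $f$ of the uniform spanning tree of a graph with $v$ vertices satisfies $\P(f-\E f\ge s)\le e^{-s^2/8v}$. For large fixed $L$, these bounds and Lemma \ref{lem:mean} give \eqref{eq:ld}.

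The rescaled kernel $\ell^{d-2}G_B(x,\cdot)$ converges in $L^1$ of the unit cube to a positive function. Fix $m$ so large that this function is close in $L^1$ to its averages over the $m^d$ congruent subcubes, and let $\ell$ be a large multiple of $m$. Since $\sigma$ is bounded, $G_B(\sigma-\zeta+\delta)(x)\ge0$ whenever the average of $\sigma$ on each subcube is at least $\zeta-\delta/2$. Now apply \eqref{eq:ld} and Lemma \ref{lem:shell} to the subcubes.
\end{proof}

\section{Two estimates for the lattice Laplacian}

\begin{lem}\label{lem:energy}
Let $N-1$ be a power of two and $\delta>0$. For $Z,a\in\R^{\cO_N}$ with $a\ge0$, let $k=k(Z,a)$ be the least nonnegative function on $\cO_N$ with $Z+a+\D k\le\delta$. Then
\[
\|Z+\D k\|_{-1}^2+\delta\sum_xk(x)\le\|Z\|_{-1}^2+R(a),
\]
where $R(a)=\sup_{h\ge0}\big(2\ip{a-\delta/2}h-|\nabla h|^2\big)$. Suppose that $a$ is random with $\E a(x)^4\le C$, and that its average over any dyadic subcube of side $s$ exceeds $\delta/2$ with probability at most $Cs^{-6}$. Then $\E R(a)\le C'N^d$.
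\end{lem}
\begin{proof}
Where $k>0$ we have $Z+\D k=\delta-a$. Hence
\[
\|Z\|_{-1}^2=\|Z+\D k\|_{-1}^2+2\ip{\delta-a}k+|\nabla k|^2,
\]
which gives the first claim.

Call a dyadic cube heavy if the average of $a$ over it exceeds $\delta/2$. If $\cO_N$ is heavy, Poincar\'e's inequality gives $R(a)\le CN^2\sum_xa(x)^2$. Otherwise subdivide $\cO_N$ dyadically, and stop at a cube if it is a single site or has a heavy child. The stopping cubes partition $\cO_N$, and none of them is heavy. Single sites contribute at most zero to $\ip{a-\delta/2}h$. On any other stopping cube $B$, of side $s$, let $h_B$ be the mean of $h$. Then
\[
2\sum_B(a-\delta/2)h\le2\sum_Ba\,(h-h_B)\le\sum_{e\subset B}(\nabla_eh)^2+Cs^2\sum_Ba^2.
\]
By the Cauchy--Schwarz inequality, $\E R(a)\le CN^d\sum_{i\ge0}4^i2^{-3i}$.
\end{proof}

\begin{lem}\label{lem:tame}
There is $C_1=C_1(d)$ with the following property. Let $f:\Z^d\to\R$ be bounded with $|\D f|\le4d$, and let $B$ be a cube of side $\ell$. Then there is an integer-valued harmonic polynomial $H$ with $|f-H|\le C_1\ell^2$ on $B\cup\partial B$.
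\end{lem}
\begin{proof}
For $i\ge4$ let $h_i$ be harmonic on the cube of side $2^i\ell$ around $B$ and equal to $f$ on its boundary. Then $|f-h_i|\le C4^i\ell^2$. Hence the third differences of $h_{i+1}-h_i$ near $B$ are at most $C2^{-i}/\ell$. Those of $h_i$ tend to zero as $i\to\infty$, since $f$ is bounded. So the third differences of $h_4$ near $B$ are at most $C/\ell$.

It follows that on $B\cup\partial B$ the function $f$ is within $C\ell^2$ of a quadratic polynomial whose Laplacian is at most $C$ in modulus. Expand this polynomial around a site of $B$ and round its coefficients to integers. Then change the coefficient of $x_1^2$ by a bounded integer to make it harmonic. The additional error is at most $C\ell^2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BTW} P.~Bak, C.~Tang and K.~Wiesenfeld. Self-organized criticality: an explanation of the $1/f$ noise. \emph{Phys. Rev. Lett.} 59 (1987).
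\bibitem{BGN} \v L.~Ba\v nas, B.~Gess and M.~Neu\ss. Stochastic partial differential equations arising in self-organized criticality. arXiv:2104.13336.
\bibitem{BJ} P.~B\'antay and I.~M.~J\'anosi. Avalanche dynamics from anomalous diffusion. \emph{Phys. Rev. Lett.} 68 (1992).
\bibitem{BDPR} V.~Barbu, G.~Da Prato and M.~R\"ockner. Stochastic porous media equations and self-organized criticality. \emph{Comm. Math. Phys.} 285 (2009).
\bibitem{BLPS} I.~Benjamini, R.~Lyons, Y.~Peres and O.~Schramm. Uniform spanning forests. \emph{Ann. Probab.} 29 (2001).
\bibitem{BR} A.~Bou-Rabee. Convergence of the random Abelian sandpile. \emph{Ann. Probab.} 49 (2021).
\bibitem{CCGS} J.~M.~Carlson, J.~T.~Chayes, E.~R.~Grannan and G.~H.~Swindle. Self-organized criticality and singular diffusion. \emph{Phys. Rev. Lett.} 65 (1990).
\bibitem{CGST} J.~M.~Carlson, E.~R.~Grannan, G.~H.~Swindle and J.~Tour. Singular diffusion limits of a class of reversible self-organizing particle systems. \emph{Ann. Probab.} 21 (1993).
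\bibitem{CS} J.~M.~Carlson and G.~H.~Swindle. Self-organized criticality: sandpiles, singularities, and scaling. \emph{Proc. Natl. Acad. Sci. USA} 92 (1995).
\bibitem{CIL} M.~G.~Crandall, H.~Ishii and P.-L.~Lions. User's guide to viscosity solutions of second order partial differential equations. \emph{Bull. Amer. Math. Soc.} 27 (1992).
\bibitem{Dhar} D.~Dhar. Self-organized critical state of sandpile automaton models. \emph{Phys. Rev. Lett.} 64 (1990).
\bibitem{Ev} L.~C.~Evans. The perturbed test function method for viscosity solutions of nonlinear PDE. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 111 (1989).
\bibitem{FLP} A.~Fey, L.~Levine and Y.~Peres. Growth rates and explosions in sandpiles. \emph{J. Stat. Phys.} 138 (2010).
\bibitem{FLW} A.~Fey, L.~Levine and D.~B.~Wilson. Driving sandpiles to criticality and beyond. \emph{Phys. Rev. Lett.} 104 (2010).
\bibitem{GR} B.~Gess and M.~R\"ockner. Singular-degenerate multivalued stochastic fast diffusion equations. arXiv:1501.01544.
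\bibitem{GPV} M.~Z.~Guo, G.~C.~Papanicolaou and S.~R.~S.~Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.} 118 (1988).
\bibitem{HJL} R.~D.~Hough, D.~C.~Jerison and L.~Levine. Sandpiles on the square lattice. \emph{Comm. Math. Phys.} 367 (2019).
\bibitem{Jar} A.~A.~J\'arai. Sandpile models. \emph{Probab. Surv.} 15 (2018).
\bibitem{JW} A.~A.~J\'arai and N.~Werning. Minimal configurations and sandpile measures. \emph{J. Theoret. Probab.} 27 (2014).
\bibitem{KW} R.~W.~Kenyon and D.~B.~Wilson. Spanning trees of graphs on surfaces and the intensity of loop-erased random walk on planar graphs. \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{LL} G.~F.~Lawler and V.~Limic. \emph{Random walk: a modern introduction}. Cambridge University Press, 2010.
\bibitem{Lev} L.~Levine. Threshold state and a conjecture of Poghosyan, Poghosyan, Priezzhev and Ruelle. \emph{Comm. Math. Phys.} 335 (2015).
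\bibitem{LP} L.~Levine and Y.~Peres. The looping constant of $\Z^d$. \emph{Random Structures Algorithms} 45 (2014).
\bibitem{Mer} C.~Merino L\'opez. Chip firing and the Tutte polynomial. \emph{Ann. Comb.} 1 (1997).
\bibitem{PS} W.~Pegden and C.~K.~Smart. Convergence of the Abelian sandpile. \emph{Duke Math. J.} 162 (2013).
\bibitem{PP} R.~Pemantle and Y.~Peres. Concentration of Lipschitz functionals of determinantal and other strong Rayleigh measures. \emph{Combin. Probab. Comput.} 23 (2014).
\bibitem{PPR} V.~S.~Poghosyan, V.~B.~Priezzhev and P.~Ruelle. Return probability for the loop-erased random walk and mean height in the Abelian sandpile model: a proof. \emph{J. Stat. Mech.} (2011), P10004.
\end{thebibliography}

\end{document}
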